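\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,amscd}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\DB}{\underline{\Omega}^0}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\title{Rational singularities and derived equivalences}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For proper schemes over an algebraically closed field, we prove that pseudo-rationality is a derived invariant. In particular, having rational singularities is a derived invariant in characteristic zero. Over the complex numbers, the same holds for Cohen--Macaulay Du Bois singularities. Both results rest on a trace formula for local sections of the canonical sheaf. By contrast, we show that reducedness, normality and $F$-regularity are not derived invariants.
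\end{abstract}

\section{Introduction}

Let $k$ be an algebraically closed field. Two proper $k$-schemes $X$ and $Y$ are \emph{derived equivalent} if there is a $k$-linear triangle equivalence between $\bD^b(\coh X)$ and $\bD^b(\coh Y)$. Such an equivalence need not send points to points, so it gives no direct comparison of local rings. It is asked in \cite[Question 1.1]{La1} which invariants of the local rings are nevertheless preserved.

The known answers concern homological conditions. Smoothness and the Gorenstein property are preserved \cite{HLS, GL}, and so are the dimension, the Cohen--Macaulay property \cite{HLS, La1} and the property of being a local complete intersection \cite{La2}. The singularities of birational geometry are of a different nature. They are defined by comparing a scheme with its birational models, and an equivalence does not transport these models. For example, the comparison of Hodge numbers of threefolds in \cite[Theorem 1.1]{Kon} assumes that both partners have rational singularities. As far as we know, it has been open whether this condition passes from one partner to the other.

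The first result settles this problem, in every characteristic; see Corollary \ref{cor:rat}. Recall that pseudo-rational singularities \cite{LT} are the same as rational singularities in characteristic zero.

\vskip 5pt

\noindent {\bf Theorem A}. {\em Let $X$ and $Y$ be derived equivalent proper $k$-schemes. Then $X$ is pseudo-rational if and only if $Y$ is. In particular, in characteristic zero, $X$ has rational singularities if and only if $Y$ has.}

\vskip 5pt

The proof needs only a fully faithful functor between schemes of equal dimension. In characteristic zero, it follows that a connected proper Cohen--Macaulay scheme $Y$ has rational singularities if and only if its perfect complexes embed, by an integral functor, into the derived category of a smooth projective variety of dimension $\dim Y$; see Corollary \ref{cor:char}. We mention that related criteria are obtained in \cite{Kov} for functors induced by morphisms of varieties, and in \cite{SV} for homologically homogeneous algebras. In both cases the functor is linear over $Y$, which is not assumed here.

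The second result treats Du Bois singularities; see Corollary \ref{cor:DB}. It is shown in \cite{Kon} that certain sums of the dimensions of global Du Bois cohomology groups are derived invariants. The following statement is about the local condition.

\vskip 5pt

\noindent {\bf Theorem B}. {\em Let $X$ and $Y$ be derived equivalent proper complex schemes, with $X$ Cohen--Macaulay. Then $X$ is Du Bois if and only if $Y$ is.}

\vskip 5pt

Consequently, Gorenstein canonical and Gorenstein semi-log canonical singularities are derived invariants over $\mathbb{C}$. The third result shows that the neighbouring conditions behave differently; see Propositions \ref{prop:normal} and \ref{prop:F}.

\vskip 5pt

\noindent {\bf Proposition}. {\em There is a reduced projective curve which is derived equivalent to a non-reduced one, and a normal projective surface which is derived equivalent to a non-normal one. If $k$ has positive characteristic, there is a projective variety with strongly $F$-regular local rings which is derived equivalent to one that is not $F$-injective.}

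\vskip 5pt

Let us describe the idea behind Theorem A. By Serre duality, a local section $s$ of $\omega_Y$ induces a morphism $P\rightarrow P\otimes\omega_X$, where $P$ is the kernel of the equivalence. The section $s$ can be recovered from traces of this morphism. Since the morphism has degree zero, it survives truncation. After pulling back to a birational model of $Y$, we truncate the kernel to a perfect complex. The traces are then regular functions, and so $s$ has no poles on the model.

Sections 2--5 contain the trace formula and the three results above, in this order. Throughout, schemes are separated and of finite type over $k$, and varieties are integral.

\section{Kernels and traces}

In this section, we recall some facts on integral functors and prove the trace formula.

\subsection{Embeddings and Serre duality}

Denote by $\bD(X)$ the derived category of complexes with quasi-coherent cohomology, and by $\Perf(X)$ the subcategory of perfect complexes. We view them as $k$-linear stable $\infty$-categories. Tensor products are derived, and we omit pullbacks along the projections of a product. A kernel $Q\in\bD(Y\times X)$ defines the functor $\Phi_Q=\bR{\rm pr}_{X*}(Q\otimes -)\colon \bD(Y)\rightarrow\bD(X)$. This identifies $\bD(Y\times X)$ with the category of $k$-linear colimit-preserving functors; see \cite[Theorem 8.9]{To}.

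Let $X$ and $Y$ be proper. By an \emph{embedding} from $Y$ to $X$, we mean a kernel $P\in\bD^b(\coh(Y\times X))$ such that $\Phi_P$ restricts to a fully faithful functor $\Perf(Y)\rightarrow\Perf(X)$. Then $\Phi_P$ is fully faithful on $\bD(Y)$.

It is known that $X$ and $Y$ are derived equivalent if and only if there is an embedding $P$ such that $\Phi_P$ is an equivalence. Indeed, by \cite[Theorem B]{CNS} and \cite{Nee}, derived equivalence amounts to the existence of an enhanced equivalence $\Perf(Y)\simeq\Perf(X)$; see \cite[Proposition 2.1]{Kon}. Its kernel represents a locally finite cohomological functor on $\Perf(Y\times X)$, and hence is bounded and coherent; see \cite{Nee, BNP}.

For a closed point $y\in Y$ and a system of parameters $f=(f_1,\dots,f_n)$ at $y$, denote by $K(f)$ the Koszul complex. We view it as a perfect complex on $Y$ supported at $y$. The following fact is standard.

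\begin{lem}\label{lem:tor}
An embedding $P$ from $Y$ to $X$ has finite Tor-dimension over $X$.
\end{lem}

\begin{proof}
Let $(y,x)$ be a closed point. Since $\Phi_P(K(f))\otimes k(x)$ is bounded, so is the complex $P\otimes k(x)\otimes K(f)$, which is supported at $(y,x)$. By Nakayama's lemma, $P\otimes k(x)$ is bounded at $(y,x)$. By the local criterion for flatness, a high syzygy of $P$ is flat over $X$ at $(y,x)$, and hence in a neighbourhood.
\end{proof}

Denote by $\omega_X^\bullet$ the dualizing complex and by $\int_X\colon H^0(X,\omega_X^\bullet)\rightarrow k$ its counit. For a perfect complex $E$, a morphism $\beta\colon E\rightarrow E\otimes M$ has a trace $\tr(\beta)\in H^0(X,M)$. Set $S_X=-\otimes\omega_X^\bullet$. For $E$ perfect and $M$ arbitrary, Serre duality is the isomorphism
$$\Hom(M,S_XE)\stackrel{\sim}\longrightarrow\Hom(E,M)^\vee,\quad u\mapsto\Big(v\mapsto\int_X\tr(uv)\Big).$$

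The next lemma is a version, on the level of kernels, of the fact that equivalences commute with the functors $S_X$; compare \cite{Ball, La1}.

\begin{lem}\label{lem:theta}
Let $P$ be an embedding from $Y$ to $X$, and set $\Phi=\Phi_P$. There is a morphism $\theta\colon P\otimes\omega_Y^\bullet\rightarrow P\otimes\omega_X^\bullet$ such that the induced morphisms $\theta_K\colon\Phi S_YK\rightarrow S_X\Phi K$ satisfy
$$\int_X\tr(\theta_K\circ\Phi(\beta))=\int_Y\tr(\beta)$$
for all $K\in\Perf(Y)$ and $\beta\colon K\rightarrow S_YK$. If $\Phi$ is an equivalence, then $\theta$ is an isomorphism.
\end{lem}

\begin{proof}
Let $\Phi^R$ be the right adjoint of $\Phi$. For $K\in\Perf(Y)$ and $M\in\bD(Y)$, there are natural equivalences of mapping complexes
\begin{align*}
\bR\Hom(M,S_YK)&\simeq\bR\Hom(K,M)^\vee\simeq\bR\Hom(\Phi K,\Phi M)^\vee\\
&\simeq\bR\Hom(\Phi M,S_X\Phi K)\simeq\bR\Hom(M,\Phi^RS_X\Phi K).
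\end{align*}
Hence $S_Y\simeq\Phi^RS_X\Phi$ on $\Perf(Y)$. By adjunction we obtain a natural transformation $\Phi S_Y\rightarrow S_X\Phi$ on $\Perf(Y)$, which is invertible if $\Phi$ is an equivalence. It extends to $\bD(Y)$ by colimits, and so comes from a morphism $\theta$ of kernels. By construction, $\beta$ and $\theta_K\circ\Phi(\beta)$ define the same linear form on $\Hom(K,K)=\Hom(\Phi K,\Phi K)$. We evaluate this form at the identity.
\end{proof}

The following result is part of \cite[Theorem 1.2]{La1}. We recall the argument.

\begin{lem}\label{lem:CM}
Let $X$ and $Y$ be derived equivalent. Then their connected components are derived equivalent in pairs. If $X$ is Cohen--Macaulay of pure dimension $n$, then so is $Y$.
\end{lem}

\begin{proof}
The connected components correspond to the indecomposable orthogonal summands of the derived category. For the second assertion, let $y\in Y$ be a closed point. Since $\Phi_P(k(y))\neq0$, there is a closed point $(y,x)$ in the support of $P$. The top cohomological degree is additive in tensor products over a local ring, and for $\omega^\bullet_{Y,y}$ it equals $-{\rm depth}\,\cO_{Y,y}$. Since $\theta$ is invertible, we get ${\rm depth}\,\cO_{Y,y}={\rm depth}\,\cO_{X,x}=n$. Each irreducible component of $Y$ contains a Cohen--Macaulay closed point lying on no other component. Hence each component has dimension $n$, and the result follows.
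\end{proof}

\subsection{A trace formula}

Let $Y$ be proper and Cohen--Macaulay of pure dimension $n$, so that $\omega_Y^\bullet=\omega_Y[n]$. Recall that $\mathcal{E}nd(\omega_Y)=\cO_Y$. For a closed point $y$, consider the pairing
$$\omega_{Y,y}\times H^n_y(\cO_Y)\longrightarrow k,\quad \langle s,\eta\rangle=\int_Ys\eta.$$
By local duality, it is non-degenerate in both variables.

A \emph{test morphism} at $y$ is a morphism $\alpha\colon K\rightarrow K[n]$, where $K$ is a perfect complex supported at $y$. It has a trace with supports $\tr_y(\alpha)\in H^n_y(\cO_Y)$. For example, let $e_f\colon K(f)\rightarrow K(f)[n]$ be given by the identity map from the term of degree $-n$ to the term of degree $0$. Then
$$\tr_y(a\,e_f)=\pm\Big[\frac{a}{f_1\cdots f_n}\Big]\quad\mbox{for } a\in\cO_{Y,y}.$$
This is immediate for $n=1$, and follows in general since traces are multiplicative. In particular, every class in $H^n_y(\cO_Y)$ is the trace of a test morphism. If $y$ is a smooth point and $f$ is a regular system of parameters, the residue theorem \cite{Lip} gives
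\begin{equation}\label{eq:res}
\langle h\,df_1\wedge\dots\wedge df_n,\ \tr_y(e_f)\rangle=\pm h(y).
\end{equation}
The signs depend only on $n$.

Let $U$ be an affine scheme, $W$ a proper scheme and $\cL$ a coherent sheaf on $W$. A \emph{twisted pair} $(Q,\sigma)$ on $U\times W$ consists of a complex $Q\in\bD^b(\coh(U\times W))$ of finite Tor-dimension over $W$ and a morphism $\sigma\colon Q\rightarrow Q\otimes\cL$. Let $\alpha\colon K\rightarrow K[n]$ be a test morphism at a closed point of $U$. The support of $Q\otimes K$ is finite over $W$, so $\Phi_Q(K)$ is perfect. We denote by
$$\tr(Q,\sigma;\alpha)\in H^n(W,\cL)$$
the trace of the composition
$$\Phi_Q(K)\xrightarrow{\Phi_Q(\alpha)}\Phi_Q(K)[n]\xrightarrow{\sigma_K[n]}\Phi_Q(K)\otimes\cL[n].$$
We use two properties of this construction.
\begin{enumerate}
\item[(T1)] A morphism $\pi\colon W'\rightarrow W$ and a map $\pi^*\cL\rightarrow\cL'$ induce, by derived pullback, a twisted pair $(Q',\sigma')$ on $U\times W'$. Then $\tr(Q',\sigma';\alpha)$ is the image of $\tr(Q,\sigma;\alpha)$ in $H^n(W',\cL')$.
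\item[(T2)] Let $Q_1\rightarrow Q_2\rightarrow Q_3$ be a fibre sequence, and let $(Q_i,\sigma_i)$ be twisted pairs such that the $\sigma_i$ form a morphism of fibre sequences. Then $\tr(Q_2,\sigma_2;\alpha)=\tr(Q_1,\sigma_1;\alpha)+\tr(Q_3,\sigma_3;\alpha)$.
\end{enumerate}
The first holds because traces commute with pullback. The second is the additivity of traces of filtered morphisms \cite[V.3.7]{Ill}. It is essential here that the morphism of fibre sequences is given in the enhanced category. If $\cL$ is invertible, this is the case for canonical truncations, and for short exact sequences of sheaves preserved by $\sigma$.

\begin{prop}\label{prop:trace}
Let $X$ and $Y$ be proper and Cohen--Macaulay of pure dimension $n$, and let $P$ be an embedding from $Y$ to $X$. Let $U\subseteq Y$ be an affine open subset, and write $P_U=P|_{U\times X}$. Then there is an $\cO(U)$-linear map
$$\omega_Y(U)\longrightarrow\Hom(P_U,P_U\otimes\omega_X),\quad s\mapsto\sigma_s,$$
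such that for each test morphism $\alpha$ at a closed point $y\in U$, we have
$$\int_X\tr(P_U,\sigma_s;\alpha)=\langle s,\tr_y(\alpha)\rangle.$$
\end{prop}

\begin{proof}
Since the dimensions agree, $\theta[-n]$ is a morphism $P\otimes\omega_Y\rightarrow P\otimes\omega_X$. Set $\sigma_s=\theta[-n]\circ(1\otimes s)$. By Lemma \ref{lem:tor}, $(P_U,\sigma_s)$ is a twisted pair. Now apply Lemma \ref{lem:theta} to $\beta=(1\otimes s)[n]\circ\alpha$. This morphism is defined on all of $Y$, because $K$ is supported at $y$.
\end{proof}

\section{Modifications and pseudo-rational singularities}

In this section, we prove Theorem A. No resolution of singularities is needed.

Recall from \cite{LT} that $X$ is \emph{pseudo-rational} if it is normal and Cohen--Macaulay, and the trace map $\pi_*\omega_W\rightarrow\omega_X$ is an isomorphism for each proper birational morphism $\pi\colon W\rightarrow X$ with $W$ normal. In characteristic zero, this is equivalent to having rational singularities, by Kempf's criterion. A \emph{modification} of a proper variety will mean a birational morphism to it from a normal projective variety.

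\subsection{Three lemmas}

Let $X$ be a pseudo-rational proper variety of dimension $n$. We call a modification $\pi\colon W\rightarrow X$ \emph{good} if $\cL_W=\pi^*\omega_X/{\rm torsion}$ is invertible. Good modifications exist, by Chow's lemma and blowing up. A modification $W'$ of a good one is good, and $\cL_{W'}$ is the pullback of $\cL_W$.

The following lemma is the only place where the birational condition on $X$ is used.

\begin{lem}\label{lem:lambda}
For each good modification $W$, there is a linear form $\lambda_W$ on $H^n(W,\cL_W)$ whose composition with $H^n(X,\omega_X)\rightarrow H^n(W,\cL_W)$ is $\int_X$.
\end{lem}

\begin{proof}
The inverse of the trace map corresponds to a morphism $\pi^*\omega_X\rightarrow\omega_W$. It factors through $\cL_W$, since $\omega_W$ is torsion-free. Let $\lambda_W$ be the induced map to $H^n(W,\omega_W)$, followed by $\int_W$. The assertion holds because the trace map is compatible with $\int_W$ and $\int_X$.
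\end{proof}

Flattening will serve as a substitute for resolution. We mention that it is used in a similar way in \cite{KSt}. A morphism $\pi\colon W'\rightarrow W$ and its product with $U$ will be denoted by the same letter.

\begin{lem}\label{lem:flat}
Let $U$ be an affine scheme and $W$ a normal projective variety.
\begin{enumerate}
\item Let $Q\in\bD^-(\coh(U\times W))$ and $m\in\mathbb{Z}$. There is a modification $\pi\colon W'\rightarrow W$ such that the sheaves $\cH^i(\bL\pi^*Q)$ with $i\geq m$ have Tor-dimension at most one over $W'$.
\item If a coherent sheaf $\cF$ on $U\times W$ has Tor-dimension at most one over $W$, then $\bL\pi^*\cF=\pi^*\cF$ for each modification $\pi\colon W'\rightarrow W$. This sheaf has Tor-dimension at most one over $W'$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), represent $Q$ by a bounded-above complex $(E^\bullet,d)$ of vector bundles. Each sheaf ${\rm Im}\,d^{i}$ is flat over a dense open subset of $W$. By \cite[Th\'eor\`eme 5.2.2]{RG}, there is a modification $\pi$ such that, for $i\geq m-1$, the quotient of $\pi^*({\rm Im}\,d^i)$ by its $\cO_{W'}$-torsion is flat over $W'$. This quotient equals ${\rm Im}(\pi^*d^i)$. Indeed, the latter is a torsion-free quotient of $\pi^*({\rm Im}\,d^i)$, and agrees with it over the generic point of $W'$. It follows that ${\rm Ker}(\pi^*d^i)$ is flat as well. Thus each of the cohomology sheaves in question is the cokernel of an injection between $W'$-flat sheaves.

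For (2), take a resolution $0\rightarrow F_1\rightarrow F_0\rightarrow\cF\rightarrow0$ by $W$-flat sheaves. The map $\pi^*F_1\rightarrow\pi^*F_0$ is injective over the generic point of $W'$, and its source is torsion-free over $W'$. Hence it is injective.
\end{proof}

Let $B$ be a smooth affine variety with \'etale coordinates $x_1,\dots,x_n$. For a closed point $b$, denote by $e_b\colon k(b)\rightarrow k(b)[n]$ the test morphism associated with the parameters $x_i-x_i(b)$. The next lemma is an instance of the familiar construction of differential forms from families of complexes; compare \cite{KM}.

\begin{lem}\label{lem:regular}
Let $(Q,\sigma)$ be a twisted pair on $B\times W$ with coefficients in $\cL$. Then $b\mapsto\tr(Q,\sigma;e_b)$ is a regular function on $B$ with values in $H^n(W,\cL)$.
\end{lem}

\begin{proof}
The complex $Q$ is perfect, since it has finite Tor-dimension over $W$ and $B\times W\rightarrow W$ is smooth. The diagonal of $B\times B$ is open and closed in the zero scheme of the regular sequence $x_i\otimes1-1\otimes x_i$. So the Koszul complex yields a morphism $e\colon\cO_\Delta\rightarrow\cO_\Delta[n]$ whose derived restriction to $\{b\}\times B$ is $e_b$. Convolving $e$ with $Q$, we obtain a morphism $e_Q\colon Q\rightarrow Q[n]$. By base change, its derived restriction to $\{b\}\times W$ is $\Phi_Q(e_b)$. Therefore, the element
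$$\tr(\sigma[n]\circ e_Q)\in H^n(B\times W,\cL)=\cO(B)\otimes_kH^n(W,\cL)$$
takes the value $\tr(Q,\sigma;e_b)$ at $b$.
\end{proof}

\subsection{Extending differential forms}

We now come to the main result of this section.

\begin{thm}\label{thm:rat}
Let $X$ be a pseudo-rational proper variety of dimension $n$, and let $Y$ be a proper Cohen--Macaulay scheme of pure dimension $n$. If there is an embedding $P$ from $Y$ to $X$, then $Y$ is pseudo-rational.
\end{thm}

\begin{proof}
Fix an affine open subset $U\subseteq Y$ and a section $s\in\omega_Y(U)$. For a good modification $W\rightarrow X$, let $(P_W,\sigma_W)$ be the twisted pair on $U\times W$, with coefficients in $\cL_W$, induced by $(P_U,\sigma_s)$. By Lemma \ref{lem:tor}, there is an integer $m$, independent of $W$, such that $P_W$ has no cohomology in degrees less than $m$. By Proposition \ref{prop:trace}, (T1) and Lemma \ref{lem:lambda}, we have
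\begin{equation}\label{eq:W}
\lambda_W\big(\tr(P_W,a\sigma_W;\alpha)\big)=\langle as,\tr_y(\alpha)\rangle
\end{equation}
for each $a\in\cO(U)$ and each test morphism $\alpha$ at a closed point $y\in U$.

\emph{Step 1: $Y$ is reduced.} Suppose that $a^2=0$. By Lemma \ref{lem:flat}(1), we may choose $W$ so that all the sheaves $\cF_i=\cH^i(P_W)$ have Tor-dimension at most one over $W$. By Lemma \ref{lem:flat}(2), this persists under further modifications, and the formation of the $\cF_i$ commutes with them. Apply Lemma \ref{lem:flat}(1) to the sheaf $\bigoplus_i\cF_i/a\cF_i$. We may then assume that the sheaves $\cF_i/a\cF_i$, and hence the sheaves $a\cF_i$, also have finite Tor-dimension over $W$.

Since $\cL_W$ is invertible, $a\sigma_W$ is compatible with the canonical truncations of $P_W$ and with the exact sequences
$$0\longrightarrow a\cF_i\longrightarrow\cF_i\longrightarrow\cF_i/a\cF_i\longrightarrow0.$$
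It induces zero on both outer terms. By (T2), the left side of (\ref{eq:W}) vanishes for all $\alpha$. By the non-degeneracy of the pairing, $as=0$. Since $s$ is arbitrary and $\omega_Y$ is faithful, we get $a=0$.

\emph{Step 2: $s$ has no poles on birational models.} Let $\rho\colon Y'\rightarrow Y$ be proper and birational, with $Y'$ normal. Let $B\subseteq\rho^{-1}(U)$ be a connected smooth affine open subset with \'etale coordinates $x_1,\dots,x_n$. Choose a dense open subset $B^\circ\subseteq B$ on which $\rho$ is an open immersion. On $B^\circ$ we write
$$s=h\,dx_1\wedge\dots\wedge dx_n.$$
We claim that $h$ extends to a regular function on $B$.

Let $Q\in\bD^-(\coh(B\times W))$ be the derived pullback of $P_W$, and let $\sigma\colon Q\rightarrow Q\otimes\cL_W$ be the pullback of $\sigma_W$. The complex $Q$ need not be bounded. By Lemma \ref{lem:flat}(1), after replacing $W$ by a modification, the truncation $Q'=\tau_{\geq m}Q$ has finite Tor-dimension over $W$. Since $\cL_W$ is invertible, truncating $\sigma$ gives a morphism $\sigma'\colon Q'\rightarrow Q'\otimes\cL_W$. So $(Q',\sigma')$ is a twisted pair on $B\times W$.

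By the choice of $m$, this pair agrees with $(P_W,\sigma_W)$ over $B^\circ$. For a closed point $b\in B^\circ$, the formulas (\ref{eq:W}) and (\ref{eq:res}) give
$$\lambda_W\big(\tr(Q',\sigma';e_b)\big)=\pm h(b),$$
with a sign independent of $b$. By Lemma \ref{lem:regular}, the left side is a regular function on all of $B$. This proves the claim.

\emph{Step 3: conclusion.} Since $Y'$ is normal, $\omega_{Y'}$ is the sheaf of rational $n$-forms which are regular on the smooth locus. The trace map $\rho_*\omega_{Y'}\rightarrow\omega_Y$ is generically the identity, and both sheaves are torsion-free. So it is injective, and it is surjective by Step 2. Finally, take $\rho$ to be the normalization. Then $\omega_Y$ is a module over $\rho_*\cO_{Y'}$, whence $\rho_*\cO_{Y'}\subseteq\mathcal{E}nd(\omega_Y)=\cO_Y$. Thus $Y$ is normal, and therefore pseudo-rational.
\end{proof}

\begin{cor}\label{cor:rat}
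Let $X$ and $Y$ be derived equivalent proper schemes. Then $X$ is pseudo-rational if and only if $Y$ is.
\end{cor}

\begin{proof}
By symmetry, we may assume that $X$ is pseudo-rational. By Lemma \ref{lem:CM}, we may assume that $X$ is connected, hence a variety. By the same lemma, $Y$ is Cohen--Macaulay of pure dimension $\dim X$. Now apply Theorem \ref{thm:rat}.
\end{proof}

\begin{cor}\label{cor:char}
Assume that $k$ has characteristic zero. A connected proper Cohen--Macaulay scheme $Y$ has rational singularities if and only if there is an embedding from $Y$ to a smooth projective variety of dimension $\dim Y$.
\end{cor}

\begin{proof}
A connected Cohen--Macaulay scheme is equidimensional, so the ``if'' part follows from Theorem \ref{thm:rat}. Conversely, let $\pi$ be a resolution of $Y$ by a projective variety. If the singularities are rational, then $\bL\pi^*$ is fully faithful by the projection formula.
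\end{proof}

We mention that the condition on the dimension cannot be dropped. By \cite{KL, Or}, in characteristic zero every projective scheme admits an embedding to some smooth projective scheme.

\section{Hochschild homology and Du Bois singularities}

In this section, we prove Theorem B. The base field is $\mathbb{C}$.

Denote by $\DB_T$ the zeroth Du Bois complex of a scheme $T$. It depends only on $T_{\rm red}$, and it computes the cdh cohomology of the structure sheaf; see \cite{HJ} and \cite[Section 2.3]{Kon}. The scheme $T$ is \emph{Du Bois} if $\cO_T\rightarrow\DB_T$ is an isomorphism.

We write $\bH^i(T)=\bH^i(T,\DB_T)$. For a closed subscheme $T'\subseteq T$, we write $\bH^i(T,T')$ for the relative group. The latter is unchanged by pullback along a proper morphism which is an isomorphism over $T\setminus T'$. If $T$ is smooth and $T'$ is a simple normal crossing divisor, it equals $H^i(T,\cO(-T'))$.

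\subsection{The cohomology of cones}

For a coherent sheaf $\cF$, we set $\mathbb{V}(\cF)=\Spec\Sym\cF$. The case $\cF=0$ of the following lemma is well known.

\begin{lem}\label{lem:cone}
Let $\cF$ be a coherent sheaf on a proper scheme $Z$ of dimension at most $d$. Then $\bH^i(\mathbb{V}(\cF))=0$ for $i>d$, and the map $H^d(\mathbb{V}(\cF),\cO)\rightarrow\bH^d(\mathbb{V}(\cF))$ is surjective.
\end{lem}

\begin{proof}
We use induction on $d$, starting with the empty scheme. Since $H^d(Z,-)$ is right exact, we may assume that $Z$ is reduced. Choose a closed subscheme $Z'$ of dimension less than $d$, with ideal $I$, such that $Z\setminus Z'$ is smooth of pure dimension $d$ and $\cF$ is locally free on it. Choose a resolution $\pi\colon\tilde Z\rightarrow Z$ of the $d$-dimensional components, which is an isomorphism over $Z\setminus Z'$. We may arrange that $E=\pi^{-1}(Z')_{\rm red}$ is a simple normal crossing divisor and that $\mathcal{G}=\pi^*\cF/{\rm torsion}$ is locally free.

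The morphism $\mathbb{V}(\mathcal{G})\rightarrow\mathbb{V}(\cF)$ is proper, and is an isomorphism over $Z\setminus Z'$. Hence
$$\bH^i\big(\mathbb{V}(\cF),\mathbb{V}(\cF|_{Z'})\big)=\bigoplus_{j\geq0}H^i\big(\tilde Z,(\Sym^j\mathcal{G})(-E)\big).$$
This vanishes for $i>d$. By induction, it maps onto $\bH^i(\mathbb{V}(\cF))$ for $i\geq d$. It remains to see that the pullback
$$H^d(Z,I\cdot\Sym^j\cF)\longrightarrow H^d\big(\tilde Z,(\Sym^j\mathcal{G})(-E)\big)$$
is surjective. Its dual is the map
$$\Hom\big((\Sym^j\mathcal{G})(-E),\omega_{\tilde Z}\big)\longrightarrow\Hom\big(I\cdot\Sym^j\cF,\cH^{-d}(\omega_Z^\bullet)\big).$$
This is injective, since a morphism to $\omega_{\tilde Z}$ is determined by its restriction to $Z\setminus Z'$.
\end{proof}

The next lemma plays the role of Lemma \ref{lem:lambda}.

\begin{lem}\label{lem:survive}
Let $X$ be proper, Cohen--Macaulay and Du Bois, of pure dimension $n$. Set $C=\mathbb{V}(\omega_X)$, and view $H^n(X,\omega_X)$ as the degree one part of $H^n(C,\cO_C)$. If $\xi\in H^n(X,\omega_X)$ maps to zero in $\bH^n(C)$, then $\int_X\xi=0$.
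\end{lem}

\begin{proof}
Let $Z$ be the singular locus of $X$, with ideal $I$. Then $\dim Z\leq n-1$. Let $\pi\colon\tilde X\rightarrow X$ be a resolution which is an isomorphism over $X\setminus Z$, such that $E=\pi^{-1}(Z)_{\rm red}$ is a simple normal crossing divisor. The dual of the morphism $\bR\pi_*\cO(-E)\rightarrow\DB_X\simeq\cO_X$ yields a morphism
$$\pi^*\omega_X\longrightarrow\cL=\omega_{\tilde X}(E),$$
which is the identity over $X\setminus Z$; compare \cite{KSS}. Let $C_Z\subseteq C$ be the preimage of $Z$. We obtain a morphism of pairs $(\mathbb{V}(\cL),\mathbb{V}(\cL|_E))\rightarrow(C,C_Z)$.

Consider the commutative diagram with exact rows
\[\begin{CD}
H^{n-1}(C_Z,\cO)@>>>H^n(C,I\cO_C)@>>>H^n(C,\cO_C)@>>>0\\
@VVV @VVV @VVV\\
\bH^{n-1}(C_Z)@>>>\bH^n(C,C_Z)@>>>\bH^n(C).
\end{CD}\]
By Lemma \ref{lem:cone}, the left vertical map is surjective. So $\xi$ has a lift $\xi'\in H^n(C,I\cO_C)$ which maps to zero in $\bH^n(C,C_Z)$. Then $\xi'$ pulls back to zero in
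$$\bH^n\big(\mathbb{V}(\cL),\mathbb{V}(\cL|_E)\big)=\bigoplus_{j\geq0}H^n\big(\tilde X,\cL^{j}(-E)\big).$$
This pullback respects the gradings. Hence the degree one part $\xi_1'\in H^n(X,I\omega_X)$, which also lifts $\xi$, maps to zero in $H^n(\tilde X,\omega_{\tilde X})$. The composition $I\omega_X\rightarrow\pi_*\omega_{\tilde X}\rightarrow\omega_X$ is the inclusion, since it is so generically. Therefore $\int_X\xi$ is the value of $\int_{\tilde X}$ on the image of $\xi_1'$, which is zero.
\end{proof}

\subsection{Classes that vanish cdh-locally}

Denote by $HH$ and $HN$ Hochschild and negative cyclic homology over $\mathbb{Q}$, and by $\mathbb{K}$ nonconnective $K$-theory with rational coefficients. For a presheaf of spectra $F$ on complex schemes, let $LF$ be its cdh sheafification. For a closed subset $Z\subseteq T$, let $F(T\mbox{ on }Z)$ be the fibre of $F(T)\rightarrow F(T\setminus Z)$. For the three theories above, this is the value on the category $\Perf_Z(T)$ of perfect complexes supported on $Z$. We set
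$$N_i(T\mbox{ on }Z)={\rm Ker}\big(\pi_iHH(T\mbox{ on }Z)\longrightarrow\pi_iLHH(T\mbox{ on }Z)\big),$$
and write $N_i(T)$ if $Z=T$.

An extension of $LHH$ to all linear stable categories is constructed in \cite[Theorem 1.2]{Kon}. We need only the following weaker statement. We give a direct proof, in the spirit of \cite{CHWW}. It uses the theorem that the fibre of the Chern character $\mathbb{K}\rightarrow HN$ satisfies cdh descent; see \cite[Theorem 4.6]{CHSW} and \cite{LaT}.

\begin{lem}\label{lem:nil}
An exact functor $\Psi\colon\Perf_Z(T)\rightarrow\Perf(T')$ of $\mathbb{C}$-linear stable $\infty$-categories sends $N_i(T\mbox{ {\rm on} }Z)$ into $N_i(T')$.
\end{lem}

\begin{proof}
Set $\mathcal{A}=\Perf_Z(T)$ and $\mathcal{A}[t]=\mathcal{A}\otimes_{\mathbb{Q}}\mathbb{Q}[t]$. The K\"unneth formula gives
$$HH(\mathcal{A}[t])=HH(\mathcal{A})\otimes(\mathbb{Q}[t]\oplus\mathbb{Q}[t]\,dt).$$
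Let $\delta\colon\mathbb{K}(\mathcal{A}[t])\rightarrow HH(\mathcal{A})[1]$ be the Dennis trace, followed by taking the coefficient of $t^0\,dt$. It is natural in $\mathcal{A}$. So it suffices to prove that $N_i(T\mbox{ on }Z)$ is the image of $\pi_{i+1}(\delta)$.

As a map of presheaves, $\delta$ factors through the cofibre of $\mathbb{K}(-)\rightarrow\mathbb{K}(-\times\mathbb{A}^1)$. This cofibre vanishes on smooth schemes. By resolution of singularities, its cdh sheafification is zero. Hence the image lies in $N_i(T\mbox{ on }Z)$.

Conversely, let $x\in N_i(T\mbox{ on }Z)$. Multiplication by $t$, followed by Connes' operator $\mathsf{B}$, is a map of presheaves $HH(-)[1]\rightarrow HN(-\times\mathbb{A}^1)$. Its composition with the map to $(LHN)(-\times\mathbb{A}^1)$ factors through $LHH[1]$, because the target is a cdh sheaf. Thus the class $\mathsf{B}(xt)\in\pi_{i+1}HN(\mathcal{A}[t])$ vanishes in $LHN$. By the descent theorem recalled above, it is the Chern character of some $u\in\pi_{i+1}\mathbb{K}(\mathcal{A}[t])$. The Dennis trace of $u$ is $\mathsf{B}(x)\,t\pm x\,dt$. Hence $\delta(u)=\pm x$.
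\end{proof}

Recall from \cite{Ke} that the presheaf $HH$ is obtained from the Hochschild complexes of affine open subsets by Zariski descent. In particular, there are maps of presheaves
$$\bR\Gamma(-,\cO)\stackrel{\iota}\longrightarrow HH\stackrel{\varepsilon}\longrightarrow\bR\Gamma(-,\cO)$$
whose composition is the identity. A morphism $\gamma\colon K\rightarrow K[n]$ in $\Perf_Z(T)$ has a class $[\gamma]\in\pi_{-n}HH(T\mbox{ on }Z)$. This class is compatible with exact functors, and $\varepsilon[\gamma]$ is the trace of $\gamma$.

Suppose that $T$ is affine and that $Z$ is defined by $n$ equations. Then $H^j_Z$ vanishes on quasi-coherent sheaves for $j>n$. The Hochschild homology sheaves are quasi-coherent, lie in non-negative homological degrees, and equal $\cO_T$ in degree zero. Hence $\iota$ and $\varepsilon$ induce mutually inverse isomorphisms
\begin{equation}\label{eq:bottom}
H^n_Z(T,\cO_T)\simeq\pi_{-n}HH(T\mbox{ on }Z).
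\end{equation}

\begin{thm}\label{thm:DB}
Let $X$ and $Y$ be proper Cohen--Macaulay complex schemes of pure dimension $n$, with $X$ Du Bois. If there is an embedding $P$ from $Y$ to $X$, then $Y$ is Du Bois.
\end{thm}

\begin{proof}
Let $y\in Y$ be a closed point. We claim that the map
\begin{equation}\label{eq:inj}
H^n_y(\cO_Y)\longrightarrow\bH^n_y(\DB_Y)
\end{equation}
is injective. Let $\eta$ lie in its kernel, and write $\eta=\tr_y(\alpha)$ for a test morphism $\alpha\colon K\rightarrow K[n]$. Let $s\in\omega_{Y,y}$. Choose an affine neighbourhood $U$ of $y$ on which $s$ is defined, and in which $\{y\}$ is cut out set-theoretically by $n$ equations.

Set $T=U\times\Spec\mathbb{C}[z]$ and $Z=\{y\}\times\Spec\mathbb{C}[z]$. Denote by $K_T$ and $\alpha_T$ the pullbacks to $T$, and set $\gamma=z\alpha_T$. The trace of $\gamma$ is $z\eta$, which vanishes in $\bH^n_Z(\DB_T)$. By (\ref{eq:bottom}), we have
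$$[\gamma]=\iota(z\eta)\in N_{-n}(T\mbox{ on }Z).$$

Let $g\colon C=\mathbb{V}(\omega_X)\rightarrow X$ be the projection, and let $Q$ be the derived pullback of $P_U$ to $U\times C$. Combining $\sigma_s$ with the tautological map $\bL g^*\omega_X\rightarrow\cO_C$, we obtain an endomorphism $\zeta$ of $Q$. Letting $z$ act by $\zeta$ turns $Q$ into a kernel $\hat Q\in\bD(T\times C)$. For each $M\in\Perf_y(U)$, we have
$$\Phi_{\hat Q}(M_T)=\Phi_Q(M)=\bL g^*\Phi_P(M),$$
which is perfect. The objects $M_T$ generate $\Perf_Z(T)$ as a thick subcategory. So $\Phi_{\hat Q}$ restricts to a functor $\Psi\colon\Perf_Z(T)\rightarrow\Perf(C)$.

By construction, $\Psi(\gamma)=\zeta_K[n]\circ\bL g^*\Phi_P(\alpha)$. Its trace is therefore the class
$$\xi=\tr(P_U,\sigma_s;\alpha)\in H^n(X,\omega_X)\subseteq H^n(C,\cO_C).$$
By Lemma \ref{lem:nil}, $[\Psi(\gamma)]$ lies in $N_{-n}(C)$. Applying $\varepsilon$ and its sheafification, we see that $\xi$ vanishes in $\bH^n(C)$. By Proposition \ref{prop:trace} and Lemma \ref{lem:survive}, we get $\langle s,\eta\rangle=\int_X\xi=0$. Since $s$ is arbitrary, $\eta=0$. This proves the claim.

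Nilpotent functions act by zero on the target of (\ref{eq:inj}), while the source is a faithful $\cO_{Y,y}$-module. Hence $Y$ is reduced. For a reduced scheme, the Grothendieck dual of $\cO_Y\rightarrow\DB_Y$ is injective on cohomology sheaves, by \cite[Theorem 3.3]{KS}. By local duality, the maps $H^i_y(\cO_Y)\rightarrow\bH^i_y(\DB_Y)$ are surjective for all $i$. They are also injective, by the claim and since $Y$ is Cohen--Macaulay. So the cone of $\cO_Y\rightarrow\DB_Y$ is a bounded coherent complex with no local cohomology at any closed point. It is therefore zero.
\end{proof}

\begin{cor}\label{cor:DB}
Let $X$ and $Y$ be derived equivalent proper complex schemes.
\begin{enumerate}
\item If $X$ is Cohen--Macaulay and Du Bois, then so is $Y$.
\item If $X$ is Gorenstein and canonical, respectively Gorenstein and semi-log canonical, then so is $Y$.
\end{enumerate}
\end{cor}

\begin{proof}
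Part (1) follows from Lemma \ref{lem:CM} and Theorem \ref{thm:DB}. For (2), the scheme $Y$ is Gorenstein by \cite[Theorem 1.3]{GL}. A Gorenstein scheme is canonical if and only if it has rational singularities \cite[Corollary 5.24]{KoM}. It is semi-log canonical if and only if it is Du Bois \cite{Do, KSS}. So we may apply Corollary \ref{cor:rat} and (1).
\end{proof}

\section{Flops and counterexamples}

In this section, we restrict the standard flop to complete intersections, in order to obtain the examples announced in the introduction. The characteristic of $k$ is again arbitrary.

\subsection{Restricting a flop}

Fix $r\geq1$ and $l\geq0$. Consider variables $x_0,\dots,x_r$ of bidegree $(1,0)$, variables $y_0,\dots,y_r$ of bidegree $(0,1)$, and variables $w_0,\dots,w_l$ of bidegree $(1,1)$. Set
$$V_+=\{x\neq0,\ (y,w)\neq0\}/\mathbb{G}_m^2\quad\mbox{and}\quad V_-=\{y\neq0,\ (x,w)\neq0\}/\mathbb{G}_m^2.$$
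These are projective bundles over $\mathbb{P}^r$. The forms $x_iy_j$ and $w_h$ define morphisms $\pi_\pm\colon V_\pm\rightarrow V_0$. Here, $V_0$ is the cone over the Segre variety $\mathbb{P}^r\times\mathbb{P}^r$ with vertex $\Lambda=\mathbb{P}^l$. The morphisms $\pi_\pm$ are isomorphisms over $V_0\setminus\Lambda$, and their exceptional loci have codimension $r+1$.

The following lemma is a variant of known results. The equivalence for $V_\pm$ is due to \cite{BO}, the tilting argument is as in \cite{VdB}, and the restriction of flop equivalences to subschemes is used in \cite{Ch}.

\begin{lem}\label{lem:flop}
Let $f_1,\dots,f_c$ be forms of bidegrees $(d_j,d_j)$ whose zero schemes $X_\pm\subseteq V_\pm$ both have codimension $c$. Then $X_+$ and $X_-$ are derived equivalent.
\end{lem}

\begin{proof}
Set $\mathcal{E}_\pm=\bigoplus_{i=0}^r\cO_{V_\pm}(i,0)$. Over $\{w_h\neq0\}$, each $V_\pm$ is the product of $\mathbb{A}^l$ with the total space of $\cO_{\mathbb{P}^r}(-1)^{r+1}$. There, $\mathcal{E}_\pm$ is the pullback of $\bigoplus_{i=0}^r\cO_{\mathbb{P}^r}(\pm i)$. By Beilinson's theorem, $\mathcal{E}_\pm$ is a generator locally over $V_0$. Moreover, $\mathcal{E}nd(\mathcal{E}_\pm)$ has no higher direct images, because $H^{>0}(\mathbb{P}^r,\cO(j))=0$ for $j\geq-r$. The two algebras $\pi_{\pm*}\mathcal{E}nd(\mathcal{E}_\pm)$ coincide, since the exceptional loci have codimension at least two. Denote this algebra by $\mathcal{A}$.

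The Koszul complex ${\rm Kos}(f)$ is defined on $V_0$, and its pullback resolves $\cO_{X_\pm}$. By the projection formula, we have
$$\bR\pi_{\pm*}\mathcal{E}nd(\mathcal{E}_\pm|_{X_\pm})\simeq\mathcal{A}\otimes{\rm Kos}(f).$$
The left side lies in non-negative degrees and the right side in non-positive degrees. So both equal $\mathcal{A}/(f)$. Hence the bundles $\mathcal{E}_\pm|_{X_\pm}$ are relative tilting generators with the same endomorphism algebra. It follows that $\bD(X_+)\simeq\bD(V_0,\mathcal{A}/(f))\simeq\bD(X_-)$. Passing to compact objects gives $\Perf(X_+)\simeq\Perf(X_-)$.
\end{proof}

\subsection{The examples}

In both examples, we use equations which treat $x$ and $y$ differently.

\begin{prop}\label{prop:normal}
For $n=1,2$, there are derived equivalent projective local complete intersections $X_+$ and $X_-$ of pure dimension $n$, such that $X_+$ has exactly one singular point and $X_-$ is singular along a curve.

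For $n=1$, the curve $X_+$ is reduced and $X_-$ is not. For $n=2$, the surface $X_+$ is normal and $X_-$ is not.
\end{prop}

\begin{proof}
Take $r=1$ and $l=n-1$. Let $o\in\Lambda$ be the point at which $w_0$ is the only nonzero coordinate. Set
$$f_j=w_0^2\,x_0y_j+g_j\quad(j=0,1),$$
where $g_0$ and $g_1$ are general cubic forms, in the coordinates of $V_0$, which vanish to order at least two at $o$. Such cubics generate the $1$-jets at every point other than $o$. By the usual dimension count, the zero scheme of $f_0,f_1$ in $V_0\setminus\Lambda$ is smooth of codimension two. It misses $\Lambda\setminus\{o\}$, since $\dim\Lambda\leq1$. The fibres $\Gamma_\pm=\pi_\pm^{-1}(o)$ are projective lines contained in $X_\pm$. Hence $X_\pm$ has codimension two, and Lemma \ref{lem:flop} applies.

The $g_j$ lie in the square of the ideal of $\Gamma_\pm$. Setting $w_0=1$, we find
$$df_j=x_0\,dy_j\ \mbox{ along }\Gamma_+,\qquad df_j=y_j\,dx_0\ \mbox{ along }\Gamma_-.$$
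The first two differentials are independent except at the point $x_0=0$. The last two are dependent everywhere. This determines the singular loci. The remaining assertions follow from Serre's criteria, since $X_\pm$ is Cohen--Macaulay.
\end{proof}

In particular, the assertion in \cite[Corollary 6.4]{LMT} that isolated singularities pass to Fourier--Mukai partners does not hold as stated.

In characteristic $p>0$, one has the implications
$$\mbox{strongly $F$-regular}\Rightarrow\mbox{$F$-rational}\Rightarrow\mbox{pseudo-rational};$$
see \cite{HH, Sm}. For Gorenstein rings, the first two conditions agree and imply $F$-purity, which in turn is equivalent to $F$-injectivity. We use the following criteria, where $\mathfrak{m}^{[p]}$ denotes the Frobenius power of an ideal $\mathfrak{m}$.
\begin{enumerate}
\item[(F1)] Let $g$ be an irreducible form in a polynomial ring with irrelevant ideal $\mathfrak{m}$. Let $A$ be a form not divisible by $g$, such that the affine hypersurface $g=0$ is regular where $A\neq0$. If $Ag^{p-1}\notin\mathfrak{m}^{[p]}$, the hypersurface is strongly $F$-regular \cite{Gl}.
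\item[(F2)] Let $(R,\mathfrak{m})$ be a regular local ring and $0\neq f\in\mathfrak{m}^{[p]}$. Then $R/(f)$ is not $F$-injective \cite{Fe}.
\item[(F3)] A local ring of a $k$-scheme is $F$-rational if its quotient by a regular sequence is \cite[Theorem 4.2]{HH}.
\end{enumerate}

\begin{prop}\label{prop:F}
Assume that $k$ has characteristic $p>0$. There are derived equivalent projective varieties $X_+$ and $X_-$ with hypersurface singularities, such that the local rings of $X_+$ are strongly $F$-regular and $X_-$ is not $F$-injective.
\end{prop}

\begin{proof}
Choose $N$ such that $\binom{N}{p}$ and $\binom{N}{p+1}$ both exceed $2N$. Take $r=2N$ and $l=0$. Let $A_0,\dots,A_r$ be distinct squarefree monomials of degree $p$ in $y_1,\dots,y_N$. Let $B_0,\dots,B_r$ be distinct squarefree monomials of degree $p+1$ in $y_{N+1},\dots,y_{2N}$. By Lemma \ref{lem:flop}, the form
$$f=\sum_{i=0}^rx_i^{p+1}(y_0A_i+B_i)$$
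defines derived equivalent hypersurfaces $X_\pm\subseteq V_\pm$. At a closed point of $V_-$ with $x=0$, we have $f\in\mathfrak{m}^{[p]}$. By (F2), $X_-$ is not $F$-injective.

Each closed fibre of $X_+\rightarrow\mathbb{P}^r$ is a hypersurface $g=0$ in $\mathbb{P}^{r+1}$, where $g=y_0A+B$. Here $A$ and $B$ are nonzero linear combinations of squarefree monomials, in disjoint sets of variables. So $g$ is irreducible, and $\partial g/\partial y_0=A$. The part of $Ag^{p-1}$ not involving $y_0$ is $AB^{p-1}$. For any monomial order, its leading monomial has all exponents at most $p-1$. By (F1), the affine cone over the fibre is strongly $F$-regular, and hence so is the fibre.

The fibres are locally cut out in $X_+$ by regular sequences. By (F3), $X_+$ is $F$-rational. Being Gorenstein, it has strongly $F$-regular local rings. It is connected and normal, hence a variety. By Lemma \ref{lem:CM} and Corollary \ref{cor:rat}, $X_-$ is connected and pseudo-rational, hence a variety as well.
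\end{proof}

We mention that global $F$-regularity is a derived invariant of normal Gorenstein projective varieties, by \cite{KV}. Proposition \ref{prop:F} shows that the local condition behaves differently. It also shows that pseudo-rationality cannot be replaced by $F$-rationality in Theorem A.

Our proof of Theorem B uses the Cohen--Macaulay hypothesis in an essential way, since the trace formula sees only the top local cohomology. We do not know the answer to the following question: is the Du Bois property a derived invariant of arbitrary proper complex schemes?

\end{document}
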